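\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\title{Mixing time of the open ASEP in the maximal current phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the asymmetric simple exclusion process on $N$ sites with open boundaries mixes in time of order $N^{3/2}$, without cutoff, throughout the closed maximal current phase. This was conjectured by Gantert, Nestoridi and Schmid. It was previously known for totally asymmetric dynamics and at the triple point.

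The argument starts from the Rains--Emrah--Janjigian--Sepp\"al\"ainen identity and proceeds by monotone comparisons of height functions. It needs no description of the stationary measure, and its constants do not depend on the boundary rates.
\end{abstract}

\section{Introduction}

In this paper we determine, up to constant factors, the mixing time of the open asymmetric simple exclusion process (ASEP) in its maximal current phase. In this phase the characteristic speed vanishes, and relaxation should take place on the KPZ time scale $N^{3/2}$. For totally asymmetric jumps, this is proved by showing that geodesics coalesce in last passage percolation on a strip. When particles jump in both directions there are no such geodesics. Moreover, away from the triple point the stationary measure is not a product measure.

We build on an observation of Landon and Sosoe \cite{LS}. They showed that the exponential identity of Rains \cite{R} and Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS}, together with monotonicity, controls a stationary height function on the cube-root scale even when the height has no path representation. We use this identity to keep the stationary ASEP height functions on $\Z$ close to planes. These then serve as comparison functions for the open system, from arbitrary initial data.

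Estimates on the scale $\sqrt N$ do not by themselves show that two configurations agree at every site. To close this gap without losing a logarithm, we first couple the configurations exactly on a short macroscopic interval. We then show that, with positive probability, this interval determines the whole future of the process.

\subsection{Main results}

Fix $q\in[0,1)$ and set $\kappa=(1-q)/2$. The open ASEP is the following Markov chain on $\{0,1\}^N$. Particles jump to the right at rate $1$ and to the left at rate $q$, subject to exclusion. At site $1$ they enter at rate $\alpha$ and leave at rate $\gamma\ge0$. At site $N$ they leave at rate $\beta$ and enter at rate $\delta\ge0$. We assume throughout that
\begin{equation}\label{eq:MC}
\alpha-\gamma\ge\kappa,\qquad \beta-\delta\ge\kappa .
\end{equation}
This is the closed maximal current phase. In the usual parametrization it reads $\max(a,b)\le1$, where $a$ is the larger root of $\alpha a^2-(1-q-\alpha+\gamma)a-\gamma=0$, and $b$ is defined in the same way from $(\beta,\delta)$. The triple point is the case of two equalities in \eqref{eq:MC}. The boundary rates may depend on $N$.

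Let $d_N(t)$ be the total variation distance to the stationary measure at time $t$, maximized over initial configurations. Let $\tmix(\varepsilon)=\inf\{t:d_N(t)\le\varepsilon\}$.

\begin{theorem}\label{thm:mix}
Assume \eqref{eq:MC}. For each $\varepsilon\in(0,1)$ there are $c,C,N_0>0$, depending only on $q$ and $\varepsilon$, such that
\[
cN^{3/2}\le \tmix(\varepsilon)\le CN^{3/2},\qquad N\ge N_0 .
\]
There is no cutoff. In fact,
\[
\lim_{\varepsilon\to0}\ \liminf_{N\to\infty}\ \frac{\tmix(\varepsilon)}{\tmix(1-\varepsilon)}=\infty .
\]
\end{theorem}

This follows from a statement about the basic coupling. Run the process from all initial configurations with the same clocks, and let $T_N$ be the first time at which all the copies agree. Equivalently, start with a second class particle at every site, and let $T_N$ be the time at which the last one leaves.

\begin{theorem}\label{thm:main}
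Assume \eqref{eq:MC}.
\begin{enumerate}
\item[(i)] For every $\tau>0$ there are $c,N_0>0$, depending only on $q$ and $\tau$, such that $\PP(T_N\le\tau N^{3/2})\ge c$ for $N\ge N_0$.
\item[(ii)] For every $p>0$ there are $\tau,N_0>0$, depending only on $q$ and $p$, such that $d_N(\tau N^{3/2})\ge1-p$ for $N\ge N_0$.
\end{enumerate}
\end{theorem}

Applying (i) on consecutive time intervals gives
\begin{equation}\label{eq:decay}
d_N(t)\le\PP(T_N>t)\le C\e^{-ctN^{-3/2}},
\end{equation}
and so the upper bound in Theorem \ref{thm:mix}. Part (ii) gives the lower bound. By (i), for every $\tau$ we also have $\tmix(1-\varepsilon)\le\tau N^{3/2}$ when $\varepsilon$ is small and $N$ is large. Since $\tmix(\varepsilon)\ge\tmix(1/2)\ge cN^{3/2}$ for $\varepsilon\le 1/2$, the last assertion of Theorem \ref{thm:mix} follows.

\medskip
\noindent{\bf Remark.} By \eqref{eq:decay}, every nonzero eigenvalue of the generator has real part at most $-cN^{-3/2}$. This is the order predicted by the Bethe ansatz \cite{dGE}. We do not prove a matching upper bound on the spectral gap.

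\subsection{Previous results}

Gantert, Nestoridi and Schmid \cite{GNS} proved that the mixing time is linear in $N$ in the high and low density phases, and that it is $O(N^3)$ at the triple point. They conjectured the order $N^{3/2}$, without cutoff, under \eqref{eq:MC}.

For the totally asymmetric process, $q=\gamma=\delta=0$, Schmid \cite{S} obtained this order up to a logarithmic factor, which was removed by Schmid and Sly \cite{SS}. Both papers use last passage percolation. For $q>0$, the closest work is that of Ferrari and Schmid \cite{FS}. They obtain the order $N^{3/2}$ at the triple point, and also treat weakly asymmetric regimes which we do not consider. To our knowledge, no upper bound with exponent $3/2$ was available for $q>0$ in the rest of the region \eqref{eq:MC}. The main content of this paper is Theorem \ref{thm:main}(i). The lower bound is much easier, and bounds of that kind appear in \cite{S,FS}.

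Several of our tools come from earlier work.
\begin{itemize}
\item Proposition \ref{prop:split} is a height function version of the microscopic concavity coupling of Bal\'azs and Sepp\"al\"ainen \cite{BS}; see also \cite{BKS}. We extend it to the boundary conditions needed here.
\item Proposition \ref{prop:tail} is known, with a better exponent, from \cite{LS2}. That paper applies the Rains--EJS identity to the stochastic six vertex model. We include a short direct proof.
\item The local comparison with two stationary processes in Section \ref{sec:local} follows an idea of Cator and Pimentel \cite{CP}.
\item Forcing coalescence by an event of positive probability in a corridor is familiar from last passage percolation \cite{BSS,SS}.
\end{itemize}
We use two exact results on $\Z$ without proof. They are the Tracy--Widom limit for step initial data \cite{J,TW} and the two-species stationary measure \cite{DJLS,M}. Each is stated where it is needed.

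\subsection{Organization of paper}

Section \ref{sec:heights} introduces the height functions and their monotonicity properties. In Section \ref{sec:EJS} we prove the Rains--EJS formula and deduce the stationary tail bound. Sections \ref{sec:upper} and \ref{sec:lower} give upper and lower bounds for heights on an interval. Section \ref{sec:local} couples two configurations on a short interval, and Section \ref{sec:proof} completes the proof of Theorem \ref{thm:main}. A routine chaining argument is given in the appendix.

Constants $c,C$ depend only on $q$ unless we say otherwise. Points such as $N/5$ are rounded to integers. Constants added to height functions are rounded to even integers.

\section{Height functions}\label{sec:heights}

\subsection{Solutions and boundary conditions}

A \emph{height function} on an interval of $\Z$ is a function $h$ with $h(x)\equiv x \pmod 2$ and $|h(x)-h(x-1)|=1$. It encodes a configuration $\eta$ by
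\[
h(x)-h(x-1)=1-2\eta_x .
\]
We write $\osc h=\max h-\min h$. For a height function $g$ and a set $A$, let
\[
g_A(x)=\min_{y\in A}\big(g(y)+|x-y|\big).
\]
This is the largest height function that agrees with $g$ on $A$. We write $g_{\le y}$ and $g_{\ge y}$ when $A$ is the part of the domain on one side of $y$.

Attach to each $x\in\Z$ an \emph{up clock} of rate $1$ and a \emph{down clock} of rate $q$, all independent. When they ring, $h(x)$ is replaced, respectively, by
\begin{equation}\label{eq:rule}
\min\{h(x-1),h(x+1)\}+1\qquad\text{or}\qquad\max\{h(x-1),h(x+1)\}-1 .
\end{equation}
A \emph{solution} on $[a,b]$ is a right-continuous, piecewise constant family of height functions $h(t,\cdot)$ which follows \eqref{eq:rule} at each $a<x<b$. Solutions on $\Z$ are given by the usual graphical construction. All solutions use the same clocks, and the restriction of a solution to a subinterval is again a solution. We center heights by
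\[
\bar h(t,x)=h(t,x)-\kappa t .
\]

We use two kinds of boundary condition. We describe them at $a$; those at $b$ are the mirror images.
\begin{itemize}
\item A \emph{reservoir} has its own up and down clocks. They set $h(a)$ to $h(a+1)+1$ and $h(a+1)-1$, respectively.
\item A \emph{ceiling} is a deterministic, nondecreasing, right-continuous function $\Gamma(t)$ with the parity of $a$. It imposes
\[
h(t,a)=\min\{h(t,a+1)+1,\ \Gamma(t)\},\qquad t\ge0 .
\]
Initial data $g$ must satisfy $g(a)\le \Gamma(0)$, and the value at $a$ is then reset by this rule. When $\Gamma=\infty$ we call the end \emph{free}.
\end{itemize}
A free left end keeps $\eta_{a+1}=1$, and a free right end keeps $\eta_b=0$. A \emph{free solution} has two free ends. The open ASEP is the solution on $[0,N]$ with reservoirs whose up and down rates are $(\alpha,\gamma)$ at $0$ and $(\beta,\delta)$ at $N$. We call it an \emph{open solution}.

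\subsection{Monotonicity}

\begin{lemma}\label{lem:mono}
Let $h,h'$ be solutions on $[a,b]$, with configurations $\eta,\eta'$.
\begin{enumerate}
\item[(a)] Suppose the initial data satisfy $h\le h'$. Then $h\le h'$ up to time $T$, provided that at each end one of the following holds up to time $T$:
\begin{itemize}
\item $h\le h'$ at that end;
\item $h'$ has a ceiling $\Gamma$, and $h\le \Gamma$ at that end;
\item both have reservoirs with the same down clock, and each up ring for $h$ is also one for $h'$.
\end{itemize}
In particular, every solution lies below the free solution with the same initial data.
\item[(b)] The order $\eta\le\eta'$ is preserved if the following two conditions hold. At $a$, either the two share a reservoir or $h'$ is free. At $b$, either they share a reservoir or $h$ is free.
\item[(c)] Call a function V-shaped if it is first nonincreasing and then nondecreasing. If $h$ is free and $h-h'$ is V-shaped at time $0$, then it is V-shaped at all times.
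\end{enumerate}
On $\Z$, both orders are preserved with no further condition.
\end{lemma}

\begin{proof}
The maps \eqref{eq:rule} and the boundary rules are monotone, and an up ring never lowers the height. This gives (a). Part (b) is the attractiveness of the basic coupling.

In (c), the V-shape means that all sites with $\eta_x>\eta'_x$ lie to the left of all sites with $\eta_x<\eta'_x$. An interior ring neither creates discrepancies nor exchanges two of opposite sign. Since $\eta_{a+1}=1$ and $\eta_b=0$, a discrepancy created at either end has the correct sign.
\end{proof}

\subsection{Splitting the initial data}

The next result replaces the statement that a geodesic starts in a given interval. Its conclusion is an exact equality.

Let $h$ be the solution with initial data $g$, either on $\Z$ or on an interval with a reservoir or a ceiling at each end. The data may be random, provided they are independent of the clocks. Given an interval $I=[y_1,y_2]$ in the domain, let
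\[
h^L,\quad h^I,\quad h^R\qquad\text{be the solutions with initial data}\qquad g_{\le y_1},\quad g_I,\quad g_{\ge y_2}.
\]
Reservoirs are kept in all three. A left ceiling is kept in $h^L$ and replaced by a free end in the other two. Likewise, a right ceiling is kept only in $h^R$.

\begin{prop}\label{prop:split}
For each $t$ there is a random variable $R\ge0$, with $\PP(R>r)\le C\e^{-cr}$, such that for all $x$
\begin{equation}\label{eq:split}
\min\{h^L(t,x),h^R(t,x)\}>h(t,x)+R\quad\Longrightarrow\quad h(t,x)=h^I(t,x).
\end{equation}
If $y_1=y_2$, then $h\ge\min\{h^L,h^R\}-R$ at time $t$.
\end{prop}

\begin{proof}
First split at a single point $y$, and call the left and right solutions $h^1,h^2$. By Lemma \ref{lem:mono}, $h\le\min\{h^1,h^2\}$ and $\eta^1\le\eta^2$. So $k=(h^1-h^2)/2$ is nondecreasing in $x$, with steps $0$ or $1$. Give a discrepancy at site $x$ the label $k(x)$.

We define a process $\zeta\in\{0,1\}^{\Z}$ on the labels, started from $\zeta_j=\mathbf 1_{\{j>0\}}$. When an interior clock at $x$ rings and both $x$ and $x+1$ are discrepancies, apply the corresponding exclusion move to $\zeta$ at their labels. At all other times $\zeta$ stays fixed. Put
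\[
D(k)=\sum_{j\le k}\zeta_j-\max\{k,0\},\qquad A=\sum_{k\in\Z}D(k).
\]
The function $D$ is nonnegative, nondecreasing for $k\le0$ and nonincreasing for $k\ge0$. Hence $D\le A$, and $D(k)=0$ for $|k|\ge A$. Consider
\[
\Phi=h^1-2\sum_{j\le k}\zeta_j=\min\{h^1,h^2\}-2D(k).
\]

We claim that $\Phi$ is a solution. At a ring between two discrepancies, this is the definition of $\zeta$. At any other interior ring at $x$, one of $\Phi-h^1$ and $\Phi-h^2$ is constant on $\{x-1,x,x+1\}$, with the same value before and after the ring. So $\Phi$ follows \eqref{eq:rule}. It also follows any shared reservoir, and it lies below any ceiling of $h$. Its initial data are $g$, so
\[
\Phi\le h\le\min\{h^1,h^2\}.
\]
Suppose that $h^1>h+4A$ at some point. Then $h^2\le h+2A$ there, so $k>A$ and $\Phi=h^2$. Therefore $h=h^2$ at that point. The same holds with the indices exchanged.

We now bound $A$. Rings between two discrepancies do not affect $(h^1,h^2)$. So, given the trajectory of this pair, $\zeta$ is an ASEP in which each bond is switched off during a prescribed set of times. The configurations accessible to $\zeta$ correspond to integer partitions, and $A$ is the size of the partition. The probability measure proportional to $q^A$ is reversible for the dynamics at each bond, and under it $A$ has an exponential tail. The dynamics is monotone in $D$, and $\zeta$ starts from the minimal state $D=0$. Hence $\PP(A>r)\le C\e^{-cr}$ at every fixed time.

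To obtain \eqref{eq:split}, split $h$ at $y_1$, and then split the right-hand solution at $y_2$. If $A_1,A_2$ are the two resulting variables, take $R=4(A_1+A_2)$. The last assertion follows from \eqref{eq:split}, because $h^I\ge h^L$ when $y_1=y_2$.
\end{proof}

\section{Stationary estimates}\label{sec:EJS}

\subsection{Rains--EJS formula}

For $\theta_-,\theta_+\in\mathbb R$, let $g^{\theta_-,\theta_+}$ be the random height function on $\Z$ which vanishes at $0$ and has independent increments $\sigma_x=g(x)-g(x-1)$. The increments have mean $m_-=\tanh\theta_-$ for $x\le0$ and mean $m_+=\tanh\theta_+$ for $x>0$. We construct them from common uniform variables, so that they increase with the parameters.

Fix $(t,x)$. Let $H(\theta_-,\theta_+)$ be the value at $(t,x)$ of the solution on $\Z$ with these data, and set
\[
\Psi(\theta)=x\log\cosh\theta+\kappa t\tanh\theta .
\]

\begin{prop}\label{prop:EJS}
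We have
\[
\E\exp\big((\theta_--\theta_+)H(\theta_-,\theta_+)\big)=\exp\big(\Psi(\theta_-)-\Psi(\theta_+)\big).
\]
\end{prop}

\begin{proof}
Let $\rho_\pm=(1-m_\pm)/2$. We first work on $[-n,n]$, with reservoirs of rates $(\rho_-,q(1-\rho_-))$ on the left and $(1-\rho_+,q\rho_+)$ on the right. Define a measure on all height functions by
\[
\omega(h)=\e^{-\theta_-h(-n)+\theta_+h(n)}
=\e^{(\theta_+-\theta_-)h(0)}\prod_{y\le0}\e^{\theta_-\sigma_y}\prod_{y>0}\e^{\theta_+\sigma_y}.
\]
We compute the net flow of mass into $h$, divided by $\omega(h)$. An interior point $y$ contributes $\kappa(\sigma_y-\sigma_{y+1})$. Since $\e^{2\theta_\pm}=(1-\rho_\pm)/\rho_\pm$, the two ends contribute $\kappa(m_--\sigma_{-n+1})$ and $\kappa(\sigma_n-m_+)$. The sum telescopes to $\kappa(m_--m_+)$. So the evolution multiplies $\omega$ by $\e^{\kappa t(m_--m_+)}$.

Now evaluate the evolved measure on the set $\{h(x)=x\}$, and sum over the initial value of $h(0)$. This gives
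\[
\E\,\e^{(\theta_--\theta_+)h(t,x)}
=\e^{\kappa t(m_--m_+)}\,\E\,\e^{(\theta_--\theta_+)h(0,x)}
=\e^{\kappa t(m_--m_+)}\Big(\frac{\cosh\theta_-}{\cosh\theta_+}\Big)^{x}.
\]
Finally let $n\to\infty$. The height at $(t,x)$ is eventually constant in $n$, and $|h(t,x)-h(0,x)|$ is at most twice the number of rings at $x$. Dominated convergence applies.
\end{proof}

\subsection{Tail bound}

For $m=\tanh\theta$, let $S_m$ be the solution on $\Z$ with data $g^{\theta,\theta}$. Its configuration is a stationary Bernoulli ASEP. Its mean is the plane
\[
P_m(t,x)=mx+\kappa(1-m^2)t=\Psi'(\theta).
\]

\begin{prop}\label{prop:tail}
If $|m|\le3/4$, $t\ge1$ and $|x-2\kappa mt|\le1$, then for $u\ge1$
\[
\PP\big(|S_m(t,x)-P_m(t,x)|>ut^{1/3}\big)\le C\e^{-cu}.
\]
\end{prop}

\begin{proof}
Let $\epsilon=t^{-1/3}$. In this proof, ``typically'' means outside an event of probability $C\e^{-cu}$. We have $|\Psi''(\theta)|\le1$ and $|\Psi'''|\le Ct$. So $\Psi'(\theta')=\Psi'(\theta)+O(t^{1/3})$ for $|\theta'-\theta|\le2\epsilon$. For $\theta_\pm$ in this range, Proposition \ref{prop:EJS} gives
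\begin{equation}\label{eq:mgf}
\E\exp\Big((\theta_--\theta_+)\big(H(\theta_-,\theta_+)-\Psi'(\theta)\big)\Big)\le C.
\end{equation}

Split $S_m$ at the origin. The two pieces of the data dominate $g^{\theta,\theta+\epsilon}$ and $g^{\theta-\epsilon,\theta}$. Hence
\[
H(\theta,\theta)\ge\min\{H(\theta,\theta+\epsilon),\,H(\theta-\epsilon,\theta)\}-R .
\]
The bound on the lower tail follows from \eqref{eq:mgf}. It holds uniformly for $\theta$ in any compact set. By translation invariance and Hoeffding's inequality, it extends to $|x-2\kappa mt|\le Ct^{2/3}$.

For the upper tail, let $h$ have data $g=g^{\theta+\epsilon,\theta-\epsilon}$. By \eqref{eq:mgf}, typically $h(t,x)\le\Psi'(\theta)+ut^{1/3}$. Split $h$ with $I=[-n,n]$, where $n=\lceil C_1ut^{2/3}\rceil$. If $g'=g^{\theta-2\epsilon,\theta-2\epsilon}$, then $g_{\ge n}\ge g'+g(n)-g'(n)$. Therefore
\[
h^R(t,x)\ge H(\theta-2\epsilon,\theta-2\epsilon)+g(n)-g'(n).
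\]
By the lower tail bound, the first term is typically at least $\Psi'(\theta)-Cut^{1/3}$. The difference $g(n)-g'(n)$ is twice a binomial variable with mean of order $\epsilon n$, so it is typically at least $cC_1ut^{1/3}$. The same bounds hold for $h^L$, using $\theta+2\epsilon$.

For $C_1$ large, \eqref{eq:split} now shows that typically $h(t,x)=h^I(t,x)$. Finally,
\[
H(\theta,\theta)\le h^I(t,x)+\max_I\,(g^{\theta,\theta}-g).
\]
The maximum is attained at $\pm n$, and is typically at most $CC_1ut^{1/3}$.
\end{proof}

The following uniform version is deduced in Appendix \ref{app}.

\begin{cor}\label{cor:plane}
Let $|m|\le3/4$, $d\ge1$, $t\le d^{3/2}$ and $2\kappa|m|t\le3d$. Then
\[
\PP\Big(\sup_{s\le t,\ |x|\le3d}|S_m(s,x)-P_m(s,x)|>u\sqrt d\Big)\le C\e^{-cu}.
\]
\end{cor}

\section{Upper bounds for the height}\label{sec:upper}

The bounds in this section are proved for free solutions. They therefore hold for all solutions, whatever happens at the ends.

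\begin{lemma}\label{lem:step}
Let $d\ge1$ be an integer, $u\ge1$ and $t=d^{3/2}/u$. There is an event of probability at least $1-C\e^{-cu}$, determined by the clocks in $(z-3d,z+3d)\times(0,t]$, on which every solution on $[z-3d,z+3d]$ satisfies
\[
\max\Big\{\max_{|x-z|\le2d}\bar h(t,x),\ \sup_{s\le t}\bar h(s,z)\Big\}\le\max_{|x-z|\le d}h(0,x)+Cu\sqrt d .
\]
\end{lemma}

\begin{proof}
Take $z=0$ and $I=[-d,d]$. It suffices to treat the free solution $h$ started from the largest height function that is at most $0$ on $I$. We may assume that $u$ is large. If $t<2d/\kappa$, then $d+t\le Cu\sqrt d$, and the claim follows by counting rings. So assume that $t\ge2d/\kappa$.

Let $\nu=d/(4\kappa t)$, so that $\nu d=u\sqrt d/(4\kappa)$. Fix $m$ with $2\kappa|m|t\le2d$, and note that $|m|+\nu\le 5/8$. By Corollary \ref{cor:plane}, outside an event of probability $C\e^{-cu}$, the processes $S_m$ and $S_{m\pm\nu}$ stay within $E=\nu d/20$ of their planes on $[0,t]\times[-3d,3d]$.

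Let $f$ be the solution on $[-3d,3d]$ whose initial data and ceilings are the values of $P_m$, rounded down to the correct parity. Comparison with $S_m+E+O(1)$ gives
\[
f\le P_m+2E+O(1).
\]
Split $f$ with the interval $I$. The plane $\Pi=P_{m+\nu}+\nu d$ satisfies
\[
\Pi(s,x)-P_m(s,x)=\nu\,(x+d-2\kappa ms-\kappa\nu s).
\]
This is nonpositive when $s=0$ and $x\le-d$, and also when $x=-3d$ and $s\le t$. So, up to $O(1)$, the plane $\Pi$ lies below the initial data and the ceiling of $f^L$. Comparison with $S_{m+\nu}+\nu d-E-O(1)$ gives $f^L\ge\Pi-2E-O(1)$.

If $s\le t$ and $|x-2\kappa ms|\le d/4$, then $\Pi-P_m\ge\nu d/2$. At such points $f^L-f\ge\nu d/4$. The same holds for $f^R$, using $P_{m-\nu}+\nu d$. By Proposition \ref{prop:split}, for each fixed $s$ we have $f=f^I$ at these points, outside a further event of probability $C\e^{-cu\sqrt d}$.

Since $h\le f^I+|m|d+O(1)$, we obtain $\bar h\le Cu\sqrt d$ at these points. Taking $s=t$ and a bounded number of values of $m$ covers $|x|\le2d$. For the supremum over time, take $m=0$ and a union bound over integer $s\le t$. Between integer times, count the rings at the origin.
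\end{proof}

\begin{prop}\label{prop:upper}
Let $\tau\in(0,1]$, $\tau n^{3/2}\le t\le2n^{3/2}$ and $y\in[0,n]$. There is a variable $\Xi\ge0$, determined by the clocks in $(0,n)\times(0,t]$, such that $\E\,\Xi\le C_\tau$ and every solution on $[0,n]$ satisfies
\[
\max_{0\le x\le n}\bar h(t,x)\le h(0,y)+\Xi\sqrt n .
\]
\end{prop}

\begin{proof}
For bounded $n$ it is enough to count rings, so let $n$ be large. By symmetry it suffices to bound the maximum over $x\le n/2$.

Put $\lambda_j=(1.1)^{-j}$. Let $W_j(y)$ be the interval with center $y+\lambda_j(n/2-y)$ and half-width $d_j=\lambda_jn/8$, for $j\ge0$ with $d_j\ge100$. These windows have the following properties.
\begin{itemize}
\item The center of $W_j(y)$ is at distance at least $4d_j$ from $\{0,n\}$.
\item Each window, when doubled about its center, contains the previous and the next one.
\item The last window is within $O(1)$ of $y$, and $W_0$ does not depend on $y$.
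\item The windows $W_j(0)$ cover $[C,n/2]$.
\end{itemize}
So Lemma \ref{lem:step} carries an upper bound from one window to a neighboring one.

Let $u\ge C/\tau$. Starting near $y$, we pass through the windows $W_j(y)$ to $W_0$, wait there, and then pass through the windows $W_j(0)$, finishing at time $t$. Give the step that leaves a window of half-width $d_j$ the duration
\[
t_j=d_j^{3/2}/u_j,\qquad u_j=u\,(n/d_j)^{1/4}.
\]
These steps take total time at most $Cn^{3/2}/u\le t/2$. They raise the bound by $C\sum_ju_j\sqrt{d_j}\le Cu\sqrt n$. The probability that one of them fails is at most $C\sum_j\e^{-cu_j}\le C\e^{-cu}$.

Fill the remaining time with $\lceil100u\rceil$ steps of equal duration from $W_0$ to itself. Each of these raises the bound by $C_\tau u\sqrt n$ and fails with probability at most $C\e^{-cu}$.

When the step leaving $W_j(0)$ begins, the time left until $t$ is between $t_j$ and $Ct_j$. Apply Lemma \ref{lem:step} once more from that moment, with this duration, to bound $\bar h(t,\cdot)$ on $W_j(0)$. The errors and probabilities sum as before. Thus the desired inequality holds with $C_\tau u^2$ in place of $\Xi$, outside an event of probability $Cu\e^{-cu}$. This proves the claim.
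\end{proof}

We also need an event on which the height grows unusually slowly. Let $G$ be the solution on $\Z$ with data $|x|$. By \cite{TW}, or \cite{J} when $q=0$,
\begin{equation}\label{eq:TW}
-(\kappa t)^{-1/3}\,\bar G(t,0)\quad\text{converges in law to the GUE Tracy--Widom distribution.}
\end{equation}
We use only that the support of the limit is unbounded above.

\begin{lemma}\label{lem:slow}
Let $M,\varepsilon,\tau>0$ and $z\in\Z$. For large $N$, there are a deterministic time $t\le\tau N^{3/2}$ and an event of probability at least $c(M,\varepsilon,\tau)>0$ with the following properties. The event is determined by the clocks in $(z-\varepsilon N,z+\varepsilon N)\times(0,t]$. On it, every solution on $[z-\varepsilon N,z+\varepsilon N]$ satisfies
\[
\bar h(t,z)\le h(0,z)-M\sqrt N .
\]
\end{lemma}

\begin{proof}
We first localize \eqref{eq:TW}. Let $\ell$ be a large integer and $t_0=\ell^{3/2}$. Then $\PP(\bar G(t_0,0)\le-\sqrt\ell)\ge2c_0$ for some $c_0>0$. Let $r$ be a large even integer, $d=r\ell$ and $m=\ell^{-1/2}$. Outside an event of probability $C\e^{-c\sqrt r}$, the processes $S_0$ and $S_{\pm m}$ stay within $r\sqrt\ell/10$ of their planes on $[0,t_0]\times[-d,d]$.

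Let $f$ be the solution on $[-d,d]$ with ceilings $\Gamma(s)=\kappa s+r\sqrt\ell/2+O(1)$ and data $\min\{|x|,\Gamma(0)+d-|x|\}$. Since $G\ge S_{\pm m}$, the solution $G$ stays above the ceilings at $\pm d$. Hence $f\le G$.

Split $f$ with $I=[-d/2,d/2]$. The data of $f^L$ and $f^R$ are at least $\Gamma(0)$. Comparison with $S_0$ gives $\bar f^L,\bar f^R\ge r\sqrt\ell/4$. So Proposition \ref{prop:split} shows that, for $r$ fixed and large enough and for all large $\ell$,
\[
\PP\big(\bar f^I(t_0,0)\le-\sqrt\ell\,\big)\ge c_0 .
\]
Here $f^I$ is the free solution on $[-d,d]$ with data $|x|$. On this event, every solution on $[-d,d]$ has $\bar h(t_0,0)\le h(0,0)-\sqrt\ell$.

Now take $\ell=\lfloor\lambda N\rfloor$ and translate the event to $z$. Impose it on $\lceil M\sqrt{N/\ell}\,\rceil$ consecutive time intervals of length $t_0$. These events are independent, and their number is bounded in $N$. They use width $r\lambda N$ and total time $O(M\lambda+\lambda^{3/2})N^{3/2}$. It remains to choose $\lambda$ small.
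\end{proof}

\section{Lower bounds for the height}\label{sec:lower}

This is where \eqref{eq:MC} enters. For $[a,b]\subset[0,N]$, a \emph{critical solution} on $[a,b]$ has reservoirs whose up rate exceeds the down rate by exactly $\kappa$. At an end equal to $0$ or $N$, we use the down clock of the open ASEP and a thinning of its up clock. At any other end, we use an auxiliary up clock of rate $\kappa$ and no down clock. By Lemma \ref{lem:mono}(a), critical solutions can be used to bound open solutions from below.

The computation in Proposition \ref{prop:EJS}, with $\theta_\pm=0$, shows that the uniform measure on configurations is stationary for the critical dynamics. A stationary critical solution $f$ therefore has three properties.
\begin{itemize}
\item At each time, its profile is a simple random walk up to a shift.
\item $\E[\bar f(t,x)-f(0,x)]=0$ for all $t$ and $x$.
\item For fixed $T$, the right-continuous version of $s\mapsto-f(T-s,\cdot)$ has the same law as $f$ on $[0,T]$, up to a shift.
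\end{itemize}
For the last one, note that time reversal with respect to the uniform measure exchanges the up and down rates. The change of sign exchanges them back.

\begin{prop}\label{prop:flat}
Let $\tau\in(0,1]$ and $\tau N^{3/2}\le t\le2N^{3/2}$. Every open solution satisfies
\[
\E\max_x\Big|\bar h(t,x)-\min_yh(0,y)\Big|\le C_\tau\sqrt N .
\]
In particular $\E\osc h(t,\cdot)\le C_\tau\sqrt N$, and $\E\osc h\le C\sqrt N$ under the stationary measure. The same bounds hold for free solutions on $[0,N]$.
\end{prop}

\begin{proof}
The bound from above is Proposition \ref{prop:upper}. For the bound from below, let $f$ be a stationary critical solution on $[0,N]$ with $f(0,0)=0$. Then
\[
h\ge f+\min_yh(0,y)-\max_yf(0,y)-2 .
\]
The variable $\bar f(t,0)$ has mean zero. By Proposition \ref{prop:upper}, its positive part has mean at most $C_\tau\sqrt N$, and hence so does its negative part. The oscillations of $f(0,\cdot)$ and $f(t,\cdot)$ have mean $O(\sqrt N)$, which completes the proof.
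\end{proof}

Over short times, we can find a comparison function with any prescribed macroscopic shape. Let $F:[0,1]\to\mathbb R$ be continuous. An \emph{$F$-barrier} on $[a,b]$ up to time $T$ is a critical solution $f$ such that
\[
\big|\bar f(s,x)-\sqrt N\,F(x/N)\big|\le\sqrt N\qquad\text{for all }s\le T,\ x\in[a,b].
\]
The existence of a barrier is an event that depends only on the clocks of the critical dynamics on $[a,b]$.

\begin{prop}\label{prop:barrier}
Given $F$ and $\varepsilon,p>0$, there is $\tau>0$ such that the following holds for large $N$. If $b-a\ge\varepsilon N$, then an $F$-barrier on $[a,b]$ up to time $\tau N^{3/2}$ exists with probability at least $1-p$.
\end{prop}

\begin{proof}
Let $f$ be a stationary critical solution on $[a,b]$. Put $n=\lceil\tau^{2/3}N\rceil$, $T=n^{3/2}$ and
\[
X(s,x)=N^{-1/2}\big(\bar f(s,x)-f(0,x)\big).
\]
We claim that
\begin{equation}\label{eq:rigid}
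\sup_{s\le T}\max_x|X(s,x)|\to0
\end{equation}
in probability, as $N\to\infty$ and then $\tau\to0$.

Let $t\in\{T,2T\}$. Apply Proposition \ref{prop:upper} on a subinterval of length $n$ containing $x$. Since $X(t,x)$ has mean zero, we get $\E|X(t,x)|\le C\tau^{1/3}$. Also, $X(t,\cdot)$ is a constant plus a difference of two rescaled simple random walks, so it is asymptotically equicontinuous. Hence $\max_x|X(t,x)|\to0$ in probability.

Fix $r>0$. Let $\sigma$ be the first time at which $X(\sigma,y)\le-r$ for some $y$. On $\{\sigma\le T\}$, apply the strong Markov property and Proposition \ref{prop:upper} on a subinterval of length $n$ containing $y$. With conditional probability at least $1/2$, we have $X(2T,y)\le-r+C\tau^{1/3}$. Therefore $\PP(\sigma\le T)\to0$.

This controls the negative part of $X$. Applied to the reversed process, it controls the negative part of $X(T,x)-X(s,x)$. Since $X(T,\cdot)$ is uniformly small, \eqref{eq:rigid} follows.

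Consider the event that $f(0,x)-f(0,a)$ is within $\sqrt N/4$ of $\sqrt N(F(x/N)-F(a/N))$ for all $x\in[a,b]$. By Donsker's theorem, it has probability at least $c(F)>0$ for large $N$. It is independent of the clocks. If it occurs and $\sup|X|\le1/4$, then a shift of $f$ is an $F$-barrier. Thus
\[
c(F)\,\PP(\text{no $F$-barrier exists})\le\PP\Big(\sup_{s\le T}\max_x|X(s,x)|>1/4\Big),
\]
and \eqref{eq:rigid} completes the proof.
\end{proof}

\section{Local coalescence}\label{sec:local}

Let $J_\varepsilon=[(\frac12-\varepsilon)N,(\frac12+\varepsilon)N]$, with $\varepsilon\le1/50$, and let $B=[N/5,4N/5]$.

\subsection{Two-species stationary measure}

We use the following result of Martin \cite{M}, which is a queueing form of the matrix product solution of \cite{DJLS}.

Let $0<\rho_1<\rho_2<1$. Let $(a_x)$ and $(s_x)$ be independent i.i.d.\ Bernoulli sequences with means $\rho_1$ and $\rho_2$. Read the sites from right to left, and let $Q\ge0$ be the stationary Markov chain with these transitions:
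\begin{itemize}
\item If $a_x=s_x$, then $Q$ is unchanged.
\item If $(a_x,s_x)=(1,0)$, then $Q$ increases by one.
\item If $(a_x,s_x)=(0,1)$, then with probability $q^Q$ the site is marked and $Q$ is unchanged, where $0^0=1$. Otherwise $Q$ decreases by one.
\end{itemize}
Put $\eta^+_x=s_x$ and $\eta^-_x=s_x-\mathbf 1_{\{x\text{ is marked}\}}$. Then the law of $(\eta^-,\eta^+)$ is stationary for the basic coupling on $\Z$. Its marginals are the Bernoulli product measures with densities $\rho_1$ and $\rho_2$.

\begin{lemma}\label{lem:sparse}
Fix $M\ge1$, and let $\rho_1=\frac12-M/\sqrt N$ and $\rho_2=\frac12+M/\sqrt N$. Then
\[
\limsup_{N\to\infty}\PP\big(\eta^-\ne\eta^+\text{ somewhere in }J_\varepsilon\big)\le C\big(M\sqrt\varepsilon+M^2\varepsilon\big).
\]
\end{lemma}

\begin{proof}
By detailed balance, $\PP(Q=k)$ is proportional to
\[
\frac{\xi^k}{\prod_{j=1}^k(1-q^j)},\qquad \xi=\frac{\rho_1(1-\rho_2)}{\rho_2(1-\rho_1)} .
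\]
The products are bounded away from zero, so $\PP(Q=k)\le C(1-\xi)\le CM/\sqrt N$.

Let $Q_0$ be the value of the chain on entering $J_\varepsilon$. Let $Y\ge0$ be the largest partial sum of $s_x-a_x$ as $J_\varepsilon$ is read. Then $Y$ is independent of $Q_0$, and $\E Y\le C(\sqrt\varepsilon+M\varepsilon)\sqrt N$. Throughout $J_\varepsilon$ we have $Q\ge Q_0-Y$. So the probability of a mark is at most
\[
\PP\big(Q_0\le Y+\log^2N\big)+Nq^{\log^2N}\le\frac{CM}{\sqrt N}\big(\E Y+\log^2N+1\big)+Nq^{\log^2N}. \qedhere
\]
\end{proof}

\subsection{Coalescence on a short interval}

\begin{lemma}\label{lem:free}
Let $\tau\in(0,1/2]$ and $p>0$. There is $\varepsilon>0$ such that the following holds for large $N$. With probability at least $1-p$, all free solutions on $B$ have the same configuration on $J_\varepsilon$ at time $t=\tau N^{3/2}$.
\end{lemma}

\begin{proof}
Let $h^1$ and $h^0$ be the free solutions started from the full and empty configurations. By Lemma \ref{lem:mono}(b), the configuration of every free solution lies between $\eta^0$ and $\eta^1$.

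Run the stationary pair $(\eta^-,\eta^+)$ of Lemma \ref{lem:sparse} on $\Z$, and let $h^\pm$ be its heights. By Lemma \ref{lem:mono}(c), the functions $h^1-h^+$ and $h^0-h^-$ are V-shaped on $B$ at time $t$.

By Proposition \ref{prop:flat}, applied on $B$, the oscillations of $h^0$ and $h^1$ at time $t$ have mean at most $C_\tau\sqrt N$. Over an interval of length $N/10$, the increment of $h^\pm$ has mean $\mp M\sqrt N/5$ and variance at most $N$. So for $M$ large, with probability at least $1-p/2$,
\begin{align*}
(h^1-h^+)(t,0.4N)&>(h^1-h^+)(t,0.3N),\\
(h^0-h^-)(t,0.6N)&>(h^0-h^-)(t,0.7N).
\end{align*}
Then $h^1-h^+$ is nondecreasing to the right of $0.4N$, and $h^0-h^-$ is nonincreasing to the left of $0.6N$. This means that
\[
\eta^-\le\eta^0\le\eta^1\le\eta^+\qquad\text{on }J_\varepsilon .
\]
With $M$ fixed, choose $\varepsilon$ by Lemma \ref{lem:sparse}.
\end{proof}

\begin{prop}\label{prop:local}
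Let $K\ge1$ and $\tau_0>0$. There are $\tau\in(0,\tau_0]$ and $\varepsilon>0$ such that the following holds for large $N$. Fix two initial height functions with oscillation at most $K\sqrt N$. With probability at least $9/10$, their open solutions have the same configuration on $J_\varepsilon$ at time $t=\tau N^{3/2}$.
\end{prop}

\begin{proof}
Let $h$ be one of the two solutions, shifted so that $-1\le h(0,\cdot)\le K\sqrt N$. By Lemma \ref{lem:free}, it is enough to show that, for small $\tau$, the function $h(t,\cdot)$ agrees on $[0.48N,0.52N]$ with a free solution on $B$, with probability at least $0.99$.

Let $F_0\equiv-2$ and $F_1\equiv K+1$. Let $F_2$ equal $-6$ on $[0,0.42]$ and $K+5$ on $[0.48,1]$, and be linear in between. Let $F_3(x)=F_2(1-x)$. Choose $\tau$ so that barriers on $[0,N]$ up to time $t$ exist for all four functions with probability at least $0.999$. We work on this event.

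The $F_0$-barrier gives $\bar h\ge-3\sqrt N$ up to time $t$. Write $B=[a,b]$. Let $f$ be the solution on $B$ with ceilings $\Gamma_a(s),\Gamma_b(s)=\kappa s-4\sqrt N+O(1)$ and initial data
\[
\min\big\{h(0,x),\ \Gamma_a(0)+x-a,\ \Gamma_b(0)+b-x\big\}.
\]
Split $f$ with $I=[0.4N,0.6N]$. The data of $f$ and $h$ agree on $I$, and $h$ stays above the ceilings. By Lemma \ref{lem:mono}(a),
\[
f\le h\le f^I\qquad\text{on }[0,t]\times B .
\]

The $F_1$-barrier lies above the data and the ceilings of $f$, so $\bar f\le(K+2)\sqrt N$. The $F_2$-barrier lies below the left ceiling. It also lies below the data of $f^L$, since these are at least $-5\sqrt N$ and have slope $1$ beyond $0.4N$. The $F_3$-barrier does the same for $f^R$. Hence
\[
\bar f^L,\ \bar f^R\ge(K+4)\sqrt N\qquad\text{on }[0.48N,0.52N].
\]
By Proposition \ref{prop:split}, $f=f^I$ on this interval at time $t$, outside an event of probability $C\e^{-c\sqrt N}$. So $h=f^I$ there, and $f^I$ is a free solution on $B$.
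\end{proof}

\section{Mixing time}\label{sec:proof}

\subsection{Forgetting the data outside an interval}

Write $J_\varepsilon=[y_1,y_2]$. Let $g$ be the height function with values in $\{0,1\}$. Let $v$ be the open solution with data $g$, and let $w$ be the open solution with data $g_{[0,y_1]\cup[y_2,N]}$. Thus $w$ starts flat outside $J_\varepsilon$, with a tent over $J_\varepsilon$. We have $w\ge v$ at all times.

\begin{prop}\label{prop:forget}
Let $K\ge1$, $\varepsilon\in(0,1/50]$ and $\tau_0\in(0,1]$. There is $c=c(K,\varepsilon,\tau_0)>0$ such that, for large $N$,
\[
\PP\big(w\ge v+K\sqrt N\text{ on all of }[0,N]\text{ at time }2\tau_0N^{3/2}\big)\ge c .
\]
\end{prop}

\begin{proof}
We use the clocks near $N/2$ to produce a deep minimum of $v$. The remaining clocks will prevent $w$ from following it.

Let $M=K+3+4C_{\tau_0}$, with the constant of Proposition \ref{prop:flat}, and set
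\[
\sigma=\inf\Big\{s:\ \min_x\bar v(s,x)\le-M\sqrt N\Big\}.
\]
Let $z_\pm=(\frac12\pm\frac\varepsilon4)N$ and $x_\pm=(\frac12\pm\frac\varepsilon2)N$. Let $O_-=[0,z_-]$ and $O_+=[z_+,N]$.

\smallskip
\emph{The outer event.} Apply Lemma \ref{lem:step} at $x_\pm$, with $d=\lfloor\varepsilon N/20\rfloor$ and a large constant $u$. This gives two events, each of probability at least $9/10$, on which
\begin{equation}\label{eq:vup}
\bar v(s,x_\pm)\le C_1\sqrt N\qquad\text{for }s\le d^{3/2}/u .
\end{equation}
They depend only on clocks in the interior of $O_\pm$. Define
\[
F(x)=\begin{cases}-M-3,&|x-\frac12|\le\varepsilon/4,\\ M+C_1+4,&|x-\frac12|=\varepsilon/2,\\ -1,&|x-\frac12|\ge3\varepsilon/4,\end{cases}
\]
with linear interpolation. Choose $\tau\le\tau_0$ so that $T=\tau N^{3/2}$ is at most $d^{3/2}/u$. By Proposition \ref{prop:barrier}, we may also require that an $F$-barrier up to time $T$ exists on each of $O_\pm$ with probability at least $9/10$. Let $\mathcal E_{\rm out}$ be the intersection of these four events. Then $\PP(\mathcal E_{\rm out})\ge1/2$.

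\smallskip
\emph{The inner event.} Apply Lemma \ref{lem:slow} with $M+1$ in place of $M$. It gives an event $\mathcal E_{\rm in}$ on which $\sigma\le T$, with $\PP(\mathcal E_{\rm in})\ge c_1>0$ uniformly in large $N$. This event depends only on the clocks in $(z_-,z_+)$. It is therefore independent of $\mathcal E_{\rm out}$.

\smallskip
\emph{Comparison up to time $\sigma$.} We work on $\mathcal E_{\rm in}\cap\mathcal E_{\rm out}$. Up to time $\sigma$,
\[
\bar w\ge\bar v\ge-M\sqrt N-2
\]
everywhere. In particular, $w$ stays above the two barriers at $z_\pm$. It also starts above them, since $w(0,\cdot)\ge0$ and $w(0,x)\ge\varepsilon N/5$ wherever $F(x/N)\ne-1$. By Lemma \ref{lem:mono}(a), $w$ stays above the barriers on $O_\pm$ until time $\sigma$. Together with \eqref{eq:vup}, this gives
\[
\bar w\ge-2\sqrt N\ \text{ outside }(x_-,x_+),\qquad w\ge v+(M+2)\sqrt N\ \text{ at }x_\pm .
\]
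The second inequality holds on all of $[x_-,x_+]$ at time $0$. Another application of Lemma \ref{lem:mono}(a) gives $w\ge v+(M+1)\sqrt N$ on this interval up to time $\sigma$. We conclude that
\[
\PP\Big(\sigma\le T,\ \min_x\bar w(\sigma,x)\ge-2\sqrt N\Big)\ge c_1/2 .
\]

\smallskip
\emph{After time $\sigma$.} The event in the last display is determined by the history up to the stopping time $\sigma$. Apply the strong Markov property and Proposition \ref{prop:flat} to $v$ and $w$. By Markov's inequality, with conditional probability at least $1/2$,
\[
w-v\ge(M-2-4C_{\tau_0})\sqrt N=(K+1)\sqrt N
\]
everywhere at time $\sigma+\tau_0N^{3/2}$. By monotonicity, $w\ge v+K\sqrt N$ at all later times.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\emph{Part (i).} Let $\tau_0\in(0,1]$. Let $h$ and $h'$ be the open solutions started from the full and empty configurations. By attractiveness, all copies have coalesced once these two configurations agree.

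By Proposition \ref{prop:flat}, there is $K=K(\tau_0)$ with the following property. At any fixed time in $[\tau_0N^{3/2},2\tau_0N^{3/2}]$, both oscillations are at most $K\sqrt N$ with probability at least $9/10$. Let $\tau$ and $\varepsilon$ be given by Proposition \ref{prop:local}, and apply that proposition from time $\tau_0N^{3/2}$. With probability at least $1/2$, at time $t_1=(\tau_0+\tau)N^{3/2}$ both oscillations are at most $K\sqrt N$ and the two configurations agree on $J_\varepsilon$.

Condition on such a pair, and restart time at $t_1$. Shift each height function so that it takes values in $[-1,K\sqrt N]$. Split both with $I=J_\varepsilon$. The data of $h^I$ and $(h')^I$ differ by a constant, so these two solutions have the same configuration at all times. Moreover,
\[
h\le v+K\sqrt N+2,\qquad h^L,\ h^R\ge w-2,
\]
and the same holds for $h'$.

Apply Proposition \ref{prop:forget} with $K+2$ in place of $K$. With probability at least $c$, at time $2\tau_0N^{3/2}$ we have
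\[
\min\{h^L,h^R\}>h+\sqrt N\qquad\text{on all of }[0,N],
\]
and likewise for $h'$. By Proposition \ref{prop:split}, outside an event of probability $C\e^{-c\sqrt N}$, this forces $h=h^I$ and $h'=(h')^I$ everywhere. The two configurations then agree. Thus $\PP(T_N\le4\tau_0N^{3/2})\ge c/4$ for large $N$. Since $\tau_0$ was arbitrary, (i) follows.

\medskip
\emph{Part (ii).} By Proposition \ref{prop:flat}, there is $K$ such that the event $\{\osc h\ge K\sqrt N\}$ has stationary probability at most $p/3$.

Start from the empty configuration, so that $h(0,x)=x$, and let $t=\tau N^{3/2}$. Let $F$ equal $-1$ on $[0,1/2]$ and then increase linearly to $F(1)=K+2$. For large $N$, any $F$-barrier on $[0,N]$ starts below $h$. So for small $\tau$, with probability at least $1-p/3$,
\[
\bar h(t,N)\ge(K+1)\sqrt N .
\]
Next apply Proposition \ref{prop:upper} on $[0,\lfloor t^{2/3}\rfloor]$ with $y=0$. For small $\tau$, it gives $\bar h(t,0)\le\sqrt N$ with probability at least $1-p/3$. Hence $\osc h(t,\cdot)\ge K\sqrt N$ with probability at least $1-2p/3$, and $d_N(t)\ge1-p$. \qed

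\appendix
\section{Proof of Corollary \ref{cor:plane}}\label{app}

Let $Z=S_m-P_m$. Stationarity, Proposition \ref{prop:tail} and Hoeffding's inequality give
\[
\PP\big(|Z(s,x)-Z(s',x')|>u\Delta\big)\le C\e^{-cu},
\]
where
\[
\Delta=1+|s-s'|^{1/3}+|x-x'-2\kappa m(s-s')|^{1/2}.
\]
When $|s-s'|<1$, we count rings in place of using Proposition \ref{prop:tail}.

For $0\le j\le\lceil\log_2d\rceil$, take a grid in $[0,t]\times[-3d,3d]$ with time spacing $4^{-j}t$ and space spacing $\lceil2^{-j}d\rceil$. It has at most $C8^j$ points. Join each point to a nearest point of the previous grid, or to the origin if $j=0$. The assumptions on $t$ give $\Delta\le C2^{-j/2}\sqrt d$ for each such pair.

By a union bound, outside an event of probability $C\e^{-cu}$, every increment at level $j$ is at most $C(u+j)2^{-j/2}\sqrt d$. Summing over $j$ bounds $|Z|$ by $Cu\sqrt d$ on the finest grid.

This grid contains every site and has time spacing at most $1$. Between two consecutive grid times, $Z(\cdot,x)$ changes by at most $1$ plus twice the number of rings at $x$. All of these $O(d^3)$ counts are at most $u\sqrt d$, outside an event of probability $Cd^3\e^{-cu\sqrt d}\le C\e^{-cu}$. \qed

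\end{document}
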